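\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Kn}{\mathcal{K}}
\newcommand{\Peb}{\mathsf{Peb}}
\newcommand{\Sq}{\mathsf{Sq}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{Weights Matter for Sums of Squares, Even on Clauses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Sum-of-Squares (SOS) proof system simulates resolution, but the known simulations use exponentially large coefficients. G\"o\"os et al.\ showed that such coefficients are unavoidable in the weaker Sherali--Adams system. It was not known whether squares remove the need for them.

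We show that they do not. There are Horn 3-CNFs on $N$ variables, refuted by unit propagation, whose SOS refutations of degree up to $N^{\Omega(1)}$ all have weight $2^{N^{\Omega(1)}}$. Consequently SOS with unary coefficients does not simulate resolution. We also give CNFs of constant width that have SOS refutations of constant degree, but whose SOS refutations all take exponentially many bits to write down. Earlier examples of this kind were not CNFs.

The main ingredient is a dual form of the doubling argument for ODD-MAX-BIT, which Chattopadhyay and Mande used to show that large weights matter in depth-2 threshold circuits.
\end{abstract}

\section{Introduction}

Sum-of-Squares is one of the strongest general methods for certifying that a set of constraints has no solution. For a clause $C$, let $A_C$ be the product of the negations of its literals, so that $A_C=1$ exactly when $C$ is false. An SOS refutation of a CNF $F$ is an identity
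\begin{equation}\label{eq:sos}
-1=\sum_j q_j^2+\sum_{C\in F}p_C\,A_C
\end{equation}
between polynomials, valid on the Boolean cube. If every $q_j^2$ is a non-negative multiple of a conjunction, it is a Sherali--Adams (SA) refutation. Most work on these systems concerns degree. However, the algorithms that search for a refutation solve a semidefinite program to limited precision, so their cost also depends on the magnitude of the coefficients, which we measure by the \emph{weight} of the refutation.

How large must the weight be? The most basic test case is resolution. A narrow resolution refutation yields an SA refutation of low degree, and hence an SOS refutation \cite{DMR09,ALN16}. The translation counts paths in the proof, so the weight can be exponential. G\"o\"os, Hollender, Jain, Maystre, Pires, Robere and Tao \cite{GHJ22} proved that this is inherent for SA, and deduced that $\mathsf{PLS}\not\subseteq\mathsf{PPADS}$ in the black-box model. Writing $\le$ for efficient simulation, the picture is
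\[
\text{Resolution}\le\text{SA}\le\text{SOS},\qquad \text{Resolution}\not\le\text{unary SA}.
\]
Their argument handles the non-negative part of an SA proof one conjunction at a time, which cannot be done inside a square. To our knowledge, it has remained open whether unary SOS simulates resolution.

A second line of work asks whether even binary notation suffices. O'Donnell \cite{OD17} observed that low-degree SOS proofs may need doubly exponential coefficients. Raghavendra and Weitz \cite{RW17} showed this over Boolean variables, and Hakoniemi \cite{Hak21} gave a Boolean system with a degree-2 refutation whose refutations all have exponential bit size. These examples consist of quadratic equations rather than clauses. As far as we know, it has also remained open whether this can happen for a CNF.

In this work we settle both questions. Our main result is that SOS needs exponential weight even to imitate unit propagation.

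\begin{theorem}\label{thm:main}
For all integers $D\ge3$ and $L\ge2$ there is an explicit Horn 3-CNF $\Peb_{D,L}$, with $O(LD^{13})$ variables and clauses, that is refuted by unit propagation. Every SOS refutation of it of degree at most $2D$ has weight at least $e^{(L-1)/(8D)}$.
\end{theorem}

If the formula has $N$ variables and $D=N^{o(1)}$, the bound is $2^{N^{1-o(1)}}$. This is close to optimal, since there is a refutation of constant degree and weight $2^{O(N)}$. A standard substitution removes the assumption on the degree. Below, the \emph{size} of a refutation is its number of monomials.

\begin{corollary}\label{cor:main}
There are explicit 6-CNFs on $N$ variables with resolution refutations of length $O(N)$ and width $6$, such that every SOS refutation has size or weight $2^{\Omega(N^{1/15})}$. In particular, unary SOS does not simulate resolution.
\end{corollary}

The tools that we develop for passing from counting constraints to clauses also answer the second question.

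\begin{theorem}\label{thm:bits}
For every large enough $D$ there is an explicit 3-CNF $\Sq_D$, with $O(D^7)$ variables and clauses, that has an SOS refutation of degree $3$. Every SOS refutation of it of degree at most $2D$ has weight at least $2^{2^{D-1}}$.
\end{theorem}

\begin{corollary}\label{cor:bits}
There are explicit 6-CNFs on $N$ variables with SOS refutations of degree $6$ and polynomial size, such that every SOS refutation with rational coefficients written in binary takes $2^{\Omega(N^{1/7})}$ bits.
\end{corollary}

\subsection{Our Techniques and Related Work}

Our starting point is the separation of $\mathsf{THR}\circ\mathsf{THR}$ from $\mathsf{THR}\circ\mathsf{MAJ}$ by Chattopadhyay and Mande \cite{CM17}. Its core is a doubling lemma, descended from \cite{Bei94,BVW07}. A low-degree polynomial that follows the ODD-MAX-BIT function must grow geometrically from one block of variables to the next, even if it may dip slightly to the wrong side of zero. The reason is that it cannot distinguish an empty block from a block with a few ones without becoming much larger on a block with many ones. By duality, the lemma supplies a distribution that is smooth on a prescribed set.

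We use the same mechanism, in its dual form, to build a pseudo-expectation. Our formula says that a path starts at the top of a layered graph, never stops, and does not reach the bottom. We divide the layers into stages, and describe a graph by counts $c_1,\dots,c_L$ that determine how many paths run through each stage. The last non-zero count plays the role of the maximal bit. We choose the counts at random, so that they drop to zero at a geometrically distributed stage. The bottom is then reached with exponentially small probability.

In an actual graph the drop would be visible as a path that stops. To hide it, we show that the low-degree moments of a randomly relabelled graph are polynomials in the counts, and we evaluate these polynomials at the forbidden counts. In effect, the paths are cancelled by a negative number of new paths, and no clause is violated there.

The difficulty is that squares may now have negative expectation. We deal with this in two steps. First, symmetry reduces the problem to polynomials that single out only a few layers. Such a polynomial can detect the negative number only if the drop happens near one of those layers. Second, we make the distribution of counts smooth enough that each detectable drop is outweighed by outcomes in which the paths multiply and stop somewhat later. This second step is the doubling argument. Unlike in \cite{CM17}, our polynomial has no lower bound at all at a few unknown positions, and we pay for this with a slower rate of growth.

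Several ingredients have precedents. Hidden paths, merging, and the hardness of approximating OR all appear in the SA lower bound of \cite{GHJ22}. Symmetry reduction for sums of squares is due to \cite{GP04,RSST18}. Potechin \cite{Pot19} combined it with moments that extend polynomially to impossible parameters. Our interpolation nodes are modelled on the dual polynomial for OR in \cite{Spa08}. For the basic semidefinite relaxation of Horn-SAT, an exponential gap was found by Guruswami and Zhou \cite{GZ12}. Large coefficients are also known to save space in cutting planes \cite{dRMN20}.

For Theorem~\ref{thm:bits} we replace doubling by the repeated squaring of \cite{OD17,RW17}, in essentially the form of Hakoniemi's system \cite{Hak21}. The new part is a translation of that system into clauses that preserves the lower bound.

\section{Preliminaries}

All polynomials are real. We write $\|g\|_1$ and $\|g\|_2$ for the norms of the coefficient vector of $g$, and $[n]=\{1,\dots,n\}$.

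\begin{definition}[SOS refutations]
The polynomials in \eqref{eq:sos} may use each variable $z$ and its twin $\bar z$, which evaluates to $1-z$. The \emph{degree} of the refutation is the largest degree of a term $q_j^2$ or $p_CA_C$. Its \emph{size} is the total number of monomials in the $q_j$ and $p_C$. Its \emph{weight} is $\sum_j\|q_j\|_1^2+\sum_C\|p_C\|_1$.
\end{definition}

Multiples of the Boolean axioms are not charged, which only strengthens our lower bounds. If the coefficients are written in unary, then size and weight are both polynomial in the length of the proof. A refutation written in binary with $b$ bits has size at most $b$ and weight $2^{O(b)}$.

For a 3-CNF $F$, let $F^\oplus$ be the 6-CNF obtained by replacing each variable $z$ by $z'\oplus z''$. Each clause $C$ becomes one clause for every assignment to its new variables that falsifies it. We recall a well-known restriction argument (see \cite{BS09}).

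\begin{lemma}\label{lem:xor}
Let $D\ge3$. If $F^\oplus$ has an SOS refutation of size less than $(4/3)^D$ and weight $W$, then $F$ has one of degree at most $2D$ and weight at most $W$.
\end{lemma}
\begin{proof}
Independently for each $z$, choose one of $z',z''$ at random and set it to a random bit. Rename the other one $z$ or $\bar z$ so that $z'\oplus z''=z$. Every axiom of $F^\oplus$ becomes $0$ or an axiom of $F$. A monomial that involves at least $D$ of the pairs $\{z',z''\}$ survives with probability at most $(3/4)^D$, so some restriction kills all such monomials. Reduce each remaining monomial to $0$ or to a conjunction without repeated variables. These have degree less than $D$, and the weight has not increased.
\end{proof}

\begin{definition}[Layered graphs and runs]
A \emph{layered graph} has layers $0,\dots,R$, each a copy of $[n]$. \emph{Step} $k$ joins layer $k-1$ to layer $k$, and the variable $e^k_{vu}$ stands for an edge from $v$ to $u$ in that step. A monomial \emph{uses} step $k$ if it contains such a variable. A \emph{run} of a monomial is its part on a maximal interval of consecutive used steps.
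\end{definition}

We allow several layered graphs at once, as well as variables that are not edges. Some layers are declared \emph{movable}. The group $G$ permutes the nodes of each movable layer independently, and fixes the variables that are not edges. We write $\av{g}$ for the average of $g$ over $G$. Different runs of a monomial touch disjoint sets of layers, so the average of a product of runs is the product of their averages.

A polynomial is \emph{$\Lambda$-symmetric} if it is fixed by all permutations of the movable layers outside the set $\Lambda$. The next lemma is the form of symmetry reduction \cite{GP04,RSST18,Pot19} that we need.

\begin{lemma}\label{lem:sym}
Let $\pE$ be a $G$-invariant linear functional on polynomials of degree at most $2D$, and let $\delta\ge0$. Suppose that $\pE[f^2]\ge-\delta\|f\|_2^2$ whenever $\deg f\le D$ and $f$ is $\Lambda$-symmetric for some set $\Lambda$ of at most $2D$ layers. Then the same inequality holds for every $f$ of degree at most $D$.
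\end{lemma}
\begin{proof}
Consider the symmetric matrix $(\pE[ww'])$ indexed by monomials of degree at most $D$. Let $\lambda$ be its least eigenvalue and $\Pi$ the orthogonal projection onto the eigenspace of $\lambda$. The matrix commutes with the action of $G$, and hence so does $\Pi$. Pick a monomial $w$ with $f=\Pi w\ne0$, and let $\Lambda$ be the set of layers that $w$ touches. Then $|\Lambda|\le2D$, and $f$ is $\Lambda$-symmetric because $w$ is. Since $\pE[f^2]=\lambda\|f\|_2^2$, we get $\lambda\ge-\delta$.
\end{proof}

\begin{lemma}\label{lem:runs}
Let $f=\sum_wa_ww$ be $\Lambda$-symmetric of degree at most $D$. Let $S$ be a set of steps such that, for each $k\in S$, the layers $k-D,\dots,k+D$ of its graph are movable and outside $\Lambda$. Write $w=r_ww'$, where $r_w$ is the product of the runs of $w$ that use a step of $S$. Then $f=\sum_wa_w\av{r_w}\,w'$.
\end{lemma}
\begin{proof}
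Group the monomials of $f$ by the set of steps that $r_w$ uses. Permutations preserve this set, so each group sums to a $\Lambda$-symmetric polynomial. Fix a group. Its runs have at most $D$ steps, so the layers that $r_w$ touches are movable and outside $\Lambda$. Averaging over these layers leaves the sum of the group unchanged. It fixes $w'$ and turns $r_w$ into $\av{r_w}$.
\end{proof}

Finally, the proof of Theorem~\ref{thm:bits} uses two known results.

\begin{lemma}[Minsky and Papert \cite{MP69}]\label{lem:MP}
A symmetric polynomial of degree $d$ agrees on $\{0,1\}^n$ with a univariate polynomial of degree at most $d$ in the sum of its variables.
\end{lemma}

\begin{theorem}[Grigoriev \cite{Gri01}]\label{thm:gri}
For real $\rho$, let $\Kn_\rho$ be the linear functional on functions on $\{0,1\}^{n}$ given by $\Kn_\rho[\prod_{i\in S}x_i]=\binom{\rho}{|S|}/\binom{n}{|S|}$. If $t\le\rho\le n-t$, then $\Kn_\rho[g^2]\ge0$ for every $g$ of degree at most $t$.
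\end{theorem}

A direct calculation shows that $\Kn_\rho[(x_1+\dots+x_n-\rho)g]=0$ for every $\rho$ and every $g$ of degree less than $n$.

\section{Hardness of locating the end of a path}\label{sec:hard}

Fix $D\ge3$ and $L\ge2$, and put
\[
B=128D,\qquad K=4BD^2,\qquad n=K^2,\qquad \ell=2D+1,\qquad R=L\ell .
\]
We work with one layered graph, all of whose layers are movable. \emph{Stage} $j\in[L]$ consists of the steps $(j-1)\ell+1,\dots,j\ell$.

For $c\in\{0,\dots,K\}^L$ define a graph $\Gamma_c$ as follows. In each step of stage $j$, each of the nodes $v\le Kc_j$ has one outgoing edge, and the other nodes have none. The edge goes from $v$ to $v$, except in the last step $j\ell$ of the stage, where it goes to $\lceil v/K\rceil$. Thus stage $j$ carries $Kc_j$ paths, which merge at its end into the nodes $1,\dots,c_j$.

We call $j\in[L-1]$ a \emph{junction}. It is \emph{broken} in $c$ if $c_j>0=c_{j+1}$. If it is not broken, then $c_j\le Kc_{j+1}$, so all paths continue into the next stage. We first show that moments are polynomials in the counts.

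\begin{lemma}\label{lem:poly}
For every polynomial $g$ of degree at most $2D$ in the edge variables, there is a unique polynomial $P_g$ of degree at most $\deg g$ such that
\[
P_g(c)=\av{g}(\Gamma_c)\qquad\text{for all }c\in[K]^L .
\]
Moreover:
\begin{enumerate}
\item[(a)] This equality also holds for $c\in\{0,\dots,K\}^L$, provided that no monomial of $g$ uses step $j\ell$ for a junction $j$ broken in $c$.
\item[(b)] If every monomial of $g$ uses step $R$, then $P_g(c)=0$ whenever $c_L=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Uniqueness holds because $K>2D$. For existence and (a), it suffices to treat a single run $r$, since averages are linear and multiply over runs. The run has fewer than $\ell$ steps, so it contains at most one step of the form $j\ell$. Restrict $\Gamma_c$ to the steps of $r$ and discard isolated nodes. There are two cases.

If $r$ contains no such step, then it lies in one stage $j$, and we get $Kc_j$ disjoint paths. If it contains step $j\ell$, we get $c_j$ copies of a fixed tree, in which $K$ paths merge and continue to the end of the run. If the run goes beyond step $j\ell$, we also get $Kc_{j+1}-c_j$ paths that start in layer $j\ell$. This description is valid as long as junction $j$ is not broken.

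In both cases we have a disjoint union of $a$ copies of one fixed graph and $b$ copies of another, where $a$ and $b$ are linear in $c$. Up to a factor independent of $c$, the value $\av{r}(\Gamma_c)$ is the number of injective, layer-preserving maps of the nodes of $r$ that send its edges to edges. Such a map meets at most $\deg r$ copies. Counting maps by the copies that they meet gives
\[
\av{r}(\Gamma_c)=\sum_{s+t\le\deg r}\theta_{s,t}\binom as\binom bt,
\]
with constants $\theta_{s,t}$ independent of $c$. This is the required polynomial.

For (b), a run that uses step $R$ lies inside stage $L$. Its polynomial depends only on $c_L$ and vanishes at $c_L=0$.
\end{proof}

When a junction is broken, $P_{f^2}(c)$ may be negative. Next we show that a nearly symmetric $f$ can exploit this at only a few junctions.

\begin{lemma}\label{lem:local}
Let $f$ be $\Lambda$-symmetric of degree at most $D$, with $|\Lambda|\le2D$. There is a set $M$ of at most $2D$ junctions such that $P_{f^2}(c)\ge0$ whenever $c\in\{0,\dots,K\}^L$ has no broken junction, or has exactly one and it lies outside $M$.
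\end{lemma}
\begin{proof}
Let $M$ consist of the junctions $j$ for which $\Lambda$ meets $\{j\ell-D,\dots,j\ell+D\}$. These intervals are disjoint, so $|M|\le2D$. If $c$ has no broken junction, then $P_{f^2}(c)=\av{f^2}(\Gamma_c)\ge0$ by Lemma~\ref{lem:poly}(a).

Now fix a junction $j\notin M$. Lemma~\ref{lem:runs} with $S=\{j\ell\}$ gives $f=\sum_wa_w\av{r_w}w'$, where no $w'$ uses step $j\ell$. For each $c$, define a polynomial in the edge variables by
\[
f_c=\sum_wa_wP_{r_w}(c)\,w' .
\]
If $c\in[K]^L$, then $\av{r_w}$ takes the value $P_{r_w}(c)$ on every relabelling of $\Gamma_c$. Hence $f=f_c$ on all these graphs, and
\begin{equation}\label{eq:extend}
P_{f^2}(c)=P_{f_c^2}(c)=\sum_{w_1,w_2}a_{w_1}a_{w_2}P_{r_{w_1}}(c)P_{r_{w_2}}(c)P_{w_1'w_2'}(c).
\end{equation}
The two ends of \eqref{eq:extend} are polynomials in $c$ of degree at most $2D<K$. They agree on $[K]^L$, so \eqref{eq:extend} holds for all $c$. If $j$ is the only broken junction of $c$, then Lemma~\ref{lem:poly}(a) applies to $f_c^2$, which does not use step $j\ell$. Therefore $P_{f^2}(c)=\av{f_c^2}(\Gamma_c)\ge0$.
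\end{proof}

\subsection{Doubling}

We now construct a distribution of counts under which all these polynomials have non-negative mean. We begin with a single step of the doubling argument. It says that a polynomial that is negative at $0$ and non-negative on $[K]$ must be much larger at a typical point of a fixed distribution.

\begin{lemma}\label{lem:step}
There is a distribution $\nu$ on $[K]$ such that every univariate polynomial $p$ of degree at most $2D$ that is non-negative on $[K]$ satisfies
\[
p(0)\ge-\frac1{16D}\E_{y\sim\nu}[p(y)].
\]
\end{lemma}
\begin{proof}
Let $d=2D$. Express $p(0)$ by Lagrange interpolation at the nodes $1$ and $Bs^2$, $s\in[d]$, all of which lie in $[K]$. The coefficient of $p(1)$ is $\prod_sBs^2/(Bs^2-1)>0$. The coefficient of $p(Bs^2)$ has absolute value
\[
\frac1{Bs^2-1}\prod_{t\in[d],\,t\ne s}\frac{t^2}{|t^2-s^2|}
=\frac1{Bs^2-1}\cdot\frac{2\,(d!)^2}{(d-s)!\,(d+s)!}\le\frac4{Bs^2}.
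\]
Hence $p(0)\ge-\frac4B\sum_sp(Bs^2)/s^2$. Let $\nu(Bs^2)$ be proportional to $1/s^2$. The claim follows from $\sum_s1/s^2<2$ and $8/B=1/(16D)$.
\end{proof}

The next lemma chains these steps together. It is our counterpart of the doubling lemma of \cite{CM17}.

\begin{lemma}\label{lem:doubling}
There is a distribution $\mu$ on $\{0,\dots,K\}^L$ with the following properties.
\begin{enumerate}
\item[(i)] Always $c_1=K$, and the non-zero entries of $c$ form an initial segment.
\item[(ii)] $\Pr_\mu[c_L\ne0]\le e^{-(L-1)/(8D)}$.
\item[(iii)] Let $P$ be a polynomial of degree at most $2D$ and $M$ a set of at most $2D$ junctions. Suppose that $P(c)\ge0$ whenever $c\in\{0,\dots,K\}^L$ has no broken junction, or has exactly one and it lies outside $M$. Then $\E_\mu[P]\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma=1/(8D)$. Start with $c_1=K$, and make one of the following moves at each junction $j=1,2,\dots$ in turn.
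\begin{itemize}
\item With probability $1-2\gamma$, \emph{stay}: set $c_{j+1}=c_j$.
\item With probability $\gamma$, \emph{refresh}: draw $c_{j+1}$ from $\nu$.
\item With probability $\gamma$, \emph{stop}: set all remaining counts to $0$ and make no more moves.
\end{itemize}
Properties (i) and (ii) are immediate.

For (iii), an \emph{outcome} is the full list of moves, including the values drawn. Call it \emph{bad} if it stops at a junction in $M$. By assumption, $P$ is non-negative on all other outcomes.

Let $\omega$ be a bad outcome that stops at $i$. Let $i'$ be the least junction after $i$ that is not in $M$, or $i'=L$ if there is none. Then $i'-i\le2D$. For $y$ in the support of $\nu$, let $\omega_y$ be the outcome that agrees with $\omega$ before $i$, refreshes to $y$ at $i$, stays at $i+1,\dots,i'-1$, and stops at $i'$ if $i'<L$. It is not bad, and
\[
\frac{\Pr[\omega_y]}{\Pr[\omega]}\ge\nu(y)\,(1-2\gamma)^{2D}\,\gamma\ge\frac{\nu(y)}{16D}.
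\]
Consider the univariate polynomial
\[
p(y)=P(c_1,\dots,c_i,\underbrace{y,\dots,y}_{i'-i},0,\dots,0),
\]
where $c_1,\dots,c_i$ are the counts of $\omega$. It has degree at most $2D$ and is non-negative on $[K]$. The value of $P$ is $p(0)$ on $\omega$ and $p(y)$ on $\omega_y$. By Lemma~\ref{lem:step},
\[
\Pr[\omega]\,p(0)+\sum_y\Pr[\omega_y]\,p(y)\ge0 .
\]
The last refresh in $\omega_y$ determines both $\omega$ and $y$, so no outcome appears in two of these inequalities. Sum them over all bad $\omega$, and add the non-negative contributions of the remaining outcomes.
\end{proof}

\section{Lower bounds}

We first assemble the pseudo-expectation, with the parameters of Section~\ref{sec:hard}.

\begin{theorem}\label{thm:psd}
The functional $\pE[g]=\E_{c\sim\mu}[P_g(c)]$, defined on polynomials of degree at most $2D$ in the edge variables, satisfies $\pE[1]=1$ and $\pE[f^2]\ge0$ for all $f$ of degree at most $D$.
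\end{theorem}
\begin{proof}
We have $P_1=1$. The functional is $G$-invariant, because $P_g$ depends only on $\av g$. Lemmas~\ref{lem:local} and~\ref{lem:doubling} give $\pE[f^2]\ge0$ for $\Lambda$-symmetric $f$ with $|\Lambda|\le2D$. Now apply Lemma~\ref{lem:sym} with $\delta=0$.
\end{proof}

The formula $\Peb_{D,L}$ has variables $z_{k,v,u}$ for $0\le k<R$, $v\in[n]$ and $0\le u\le n$. The intended meaning is that node $v$ of layer $k$ has no edge to any of the nodes $1,\dots,u$ of the next layer. The clauses are as follows.
\begin{enumerate}
\item[(P1)] $z_{k,v,0}$, for all $k$ and $v$.
\item[(P2)] $z_{k,v,u-1}\wedge z_{k+1,u,n}\rightarrow z_{k,v,u}$, for all $k\le R-2$ and $v,u\in[n]$.
\item[(P3)] $z_{R-1,v,n}$, for all $v$.
\item[(P4)] $\neg z_{0,1,n}$.
\end{enumerate}
This is a pebbling formula on a graph of in-degree two. It has $N=O(Rn^2)=O(LD^{13})$ variables and $O(N)$ clauses. Unit propagation derives every $z_{k,v,n}$, for decreasing $k$, and contradicts (P4).

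For the upper bound mentioned in the introduction, note that the axiom $A=ab\bar z$ of a clause $a\wedge b\rightarrow z$ satisfies $\bar z\le\bar a+\bar b+A$ on the cube. The slack is a sum of conjunctions of three literals. Adding these inequalities along the propagation, with multipliers that count paths, gives a refutation of constant degree and weight $2^{O(N)}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a refutation of degree at most $2D$ and substitute
\[
z_{k,v,u}=1-\sum_{u'\le u}e^{k+1}_{vu'},\qquad \bar z_{k,v,u}=1-z_{k,v,u}.
\]
This does not increase degrees. Every $\Gamma_c$ has out-degree at most one, so on its relabellings these expressions are Boolean and \eqref{eq:sos} holds. By uniqueness in Lemma~\ref{lem:poly}, the two sides of \eqref{eq:sos} have the same polynomial $P$. Theorem~\ref{thm:psd} then gives
\[
\sum_C\pE[p_CA_C]\le-1 .
\]
We examine the terms $g=p_CA_C$ one type at a time.

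If $c\in[K]^L$, then every edge of $\Gamma_c$ before step $R$ ends at a node with an outgoing edge. So the clauses (P1) and (P2) hold on all relabellings of $\Gamma_c$, and $P_g=0$ for them.

If also $c_1=K$, then every node of layer $0$ has an outgoing edge, so (P4) holds. For this clause $P_g(K,\cdot)$ vanishes on $[K]^{L-1}$ and hence identically. Thus $\pE[g]=0$ by Lemma~\ref{lem:doubling}(i).

For a clause (P3) we have $A_C=\sum_ue^R_{vu}$. By Lemma~\ref{lem:poly}(b), $P_g(c)=0$ if $c_L=0$. If $c$ is in the support of $\mu$ and $c_L\ne0$, then $c\in[K]^L$. In that case $P_g(c)$ is an average of values of $p_CA_C$ at Boolean points, so $|P_g(c)|\le\|p_C\|_1$, where the norm is taken before the substitution.

Altogether $1\le\Pr_\mu[c_L\ne0]\cdot\sum_C\|p_C\|_1$, and Lemma~\ref{lem:doubling}(ii) finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $\Peb_{D,L}^\oplus$ with $L=8D^2+1$, so that $N=O(D^{15})$. Each step of unit propagation becomes an implication among constantly many clauses on at most six variables. This gives a resolution refutation of length $O(N)$ and width $6$. By Lemma~\ref{lem:xor} and Theorem~\ref{thm:main}, an SOS refutation of size less than $(4/3)^D$ has weight at least $e^D$.
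\end{proof}

\subsection{Doubly exponential weight}

We now prove Theorem~\ref{thm:bits}, with a fresh choice of parameters:
\[
m=3D,\qquad n=6m^2,\qquad R=(2D+1)^2+1,\qquad \eps_i=2^{-2^i},\qquad \eps=\eps_D .
\]
The \emph{base variables} $x$ form blocks $0,\dots,D$ of $2m$ variables each. Let $s_i$ be the sum of block $i$. Put $y_i=s_i-m$ for $i<D$, and $y_D=s_D$. Consider the equations
\begin{equation}\label{eq:base}
2y_0=1,\qquad y_i=y_{i-1}^2\quad(1\le i\le D).
\end{equation}
Over the reals they force $y_i=\eps_i$. After expanding and moving negative terms across, each of them has the form $\sum_{v\in[n]}\alpha_v=\sum_{v\in[n]}\beta_v$. Here every $\alpha_v$ and $\beta_v$ is $0$, $1$, or a product of at most two base variables.

Each equation receives its own layered graph with $R$ steps, in which the layers $1,\dots,R-1$ are movable. We require its edges to form disjoint paths from the true $\alpha_v$ to the true $\beta_v$:
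\begin{equation}\label{eq:flow}
\sum_ue^1_{vu}=\alpha_v,\qquad\sum_ue^k_{uv}=\sum_ue^{k+1}_{vu}\quad(1\le k<R),\qquad\sum_ue^R_{uv}=\beta_v .
\end{equation}
Introduce a Boolean variable for each partial sum of each row and each column of each matrix $e^k$. We regard it as belonging to step $k$. The recurrences for these partial sums and the conditions \eqref{eq:flow} are now equations in at most three Boolean variables each. For each of them, include one clause for every assignment to its variables that violates it. Finally, include the unit clause $\neg x$ for every $x$ in block $D$. This is the formula $\Sq_D$. It has $O(DRn^2)=O(D^7)$ variables and clauses.

\begin{lemma}\label{lem:upper}
$\Sq_D$ has an SOS refutation of degree $3$.
\end{lemma}
\begin{proof}
Write $g\equiv h$ if $g-h$ agrees on the cube with a real linear combination of the axioms $A_C$. The two sides of each small equation are equivalent in this sense, since their difference is supported on the forbidden assignments. Summing over a layered graph gives $\sum_v\alpha_v\equiv\sum_v\beta_v$. So $\delta_i=y_i-\eps_i$ satisfies
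\[
\delta_0\equiv0,\qquad\delta_i\equiv\delta_{i-1}^2+2\eps_{i-1}\delta_{i-1}.
\]
Thus $\delta_D$ is equivalent to a positive combination of the squares $\delta_i^2$, $i<D$. The unit clauses give $\delta_D\equiv-\eps$. Divide by $\eps$.
\end{proof}

For the lower bound, start with the base variables. Let $\Kn$ be the product of the functionals $\Kn_{m+\eps_i}$ on the blocks $i<D$ and $\Kn_\eps$ on block $D$.

\begin{lemma}\label{lem:base}
The functional $\Kn$ has the following properties.
\begin{enumerate}
\item[(a)] $\Kn[(\sum_v\alpha_v-\sum_v\beta_v)\,h]=0$ for each equation in \eqref{eq:base} and each $h$ of degree at most $4D$.
\item[(b)] $|\Kn[w]|\le\eps$ for every monomial $w$ of degree at most $4D$ that contains a variable of block $D$.
\item[(c)] $\Kn[g^2]\ge-\eps\|g\|_1^2$ for every $g$ of degree at most $2D$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the difference of the two sides is a quadratic polynomial in the $y_i$ that vanishes at $y_i=\eps_i$. It is therefore a combination of the $y_i-\eps_i$ with affine coefficients. Apply the remark after Theorem~\ref{thm:gri}.

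For (b), each block $i<D$ contributes a product of factors $(m+\eps_i-t)/(2m-t)$ with $0\le t<4D$, all of absolute value at most $1$. Block $D$ contributes $\binom\eps t/\binom{2m}t$ for some $t\ge1$, which has absolute value at most $\eps$.

For (c), let $\Kn'$ be the same product with evaluation at $0$ on block $D$. By Theorem~\ref{thm:gri}, its moment matrix on monomials of degree at most $2D$ is a principal submatrix of a Kronecker product of positive semidefinite matrices. So $\Kn'[g^2]\ge0$. By (b), $|\Kn[g^2]-\Kn'[g^2]|\le\eps\|g\|_1^2$.
\end{proof}

We extend $\Kn$ to the edge variables. Let $\pi\in G$ be uniform, and let $\pi_k$ be its permutation of layer $k$ of a given graph, with $\pi_0$ and $\pi_R$ the identity. To \emph{drive} step $k$ by $\alpha$ is to substitute $\alpha_v$ for $e^k_{\pi_{k-1}(v),\pi_k(v)}$, for all $v$, and $0$ for the other edges of that step. Driving by $\beta$ is defined in the same way.

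A \emph{cut} $\kappa$ selects one step in each graph. The substitution $\sigma_{\kappa,\pi}$ drives the steps up to the selected one by $\alpha$, and the later steps by $\beta$. A monomial \emph{avoids} $\kappa$ if it uses none of the selected steps.

For a run $r$ of degree at most $2D$, let $T(r)$ be its average over $\pi$ when driven by $\beta$ if $r$ uses step $R$, and by $\alpha$ otherwise. For a monomial $w$ of degree at most $2D$, let $T(w)$ be the product of its base variables and of $T(r)$ over its runs. Then $\deg T(w)\le2\deg w$ and $\|T(w)\|_1\le1$. Define
\[
\pE[w]=\Kn[T(w)]
\]
and extend linearly. This functional is $G$-invariant, and $\pE[1]=1$.

\begin{lemma}\label{lem:cut}
Let $w$ be a monomial that avoids $\kappa$, and let $h$ be a polynomial in the base variables with $\deg h+2\deg w\le4D$. Then $\Kn[h\,T(w)]=\Kn[h\,\E_\pi\sigma_{\kappa,\pi}(w)]$.
\end{lemma}
\begin{proof}
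The average over $\pi$ multiplies over the runs of $w$, and each run is driven entirely by $\alpha$ or entirely by $\beta$. A run that uses step $1$ or step $R$ is driven as in the definition of $T$. Any other run $r$ touches only movable layers, so its average is symmetric in the driving list. By Lemma~\ref{lem:MP}, its two possible averages are $Q(\sum_v\alpha_v)$ and $Q(\sum_v\beta_v)$, for a single polynomial $Q$ of degree at most $\deg r$. Their difference is a multiple of $\sum_v\alpha_v-\sum_v\beta_v$. By Lemma~\ref{lem:base}(a), we may exchange them one run at a time.
\end{proof}

\begin{lemma}\label{lem:almost}
Let $V$ be the number of base and edge variables. Every $f$ of degree at most $D$ in these variables satisfies $\pE[f^2]\ge-\eps(V+1)^D\|f\|_2^2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:sym}, we may assume that $f$ is $\Lambda$-symmetric with $|\Lambda|\le2D$. The movable layers of each graph split into $2D+1$ intervals of length $2D+1$, and one of these misses $\Lambda$. So there is a cut $\kappa$ to whose steps Lemma~\ref{lem:runs} applies. It gives $f=\sum_wa_w\av{r_w}w'$, where each $w'$ avoids $\kappa$.

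Consider one term $\av{r_1}\av{r_2}w_1'w_2'$ of $f^2$. All its monomials use the same set of at most $2D<R$ steps, so they avoid a common cut $\kappa'$. The polynomial $\sigma_{\kappa',\pi}(\av{r_i})$ does not depend on $\pi$, and it equals $\E_\pi\sigma_{\kappa',\pi}(r_i)$. Repeated use of Lemma~\ref{lem:cut} gives
\begin{align*}
\pE\big[\av{r_1}\av{r_2}w_1'w_2'\big]
&=\Kn\Big[\E_\pi\sigma_{\kappa',\pi}(r_1)\cdot\E_\pi\sigma_{\kappa',\pi}(r_2)\cdot\E_\pi\sigma_{\kappa',\pi}(w_1'w_2')\Big]\\
&=\Kn\big[T(r_1)\,T(r_2)\,T(w_1'w_2')\big]\\
&=\Kn\Big[T(r_1)\,T(r_2)\,\E_\pi\sigma_{\kappa,\pi}(w_1'w_2')\Big].
\end{align*}
Summing over all terms, we get $\pE[f^2]=\E_\pi\Kn[g_\pi^2]$, where $g_\pi=\sum_wa_wT(r_w)\,\sigma_{\kappa,\pi}(w')$. Here $\deg g_\pi\le2D$ and $\|g_\pi\|_1^2\le\|f\|_1^2\le(V+1)^D\|f\|_2^2$. Now apply Lemma~\ref{lem:base}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bits}]
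The upper bound is Lemma~\ref{lem:upper}. Take a refutation of degree at most $2D$ and weight $W$. Replace each twin $\bar z$ by $1-z$, and each partial-sum variable by the corresponding sum of edges. This multiplies the $1$-norm of a polynomial of degree $d$ by at most $(n+1)^d$.

Let $w$ be a monomial of degree at most $2D$ in the literals of $\Sq_D$. Choose a cut that selects no step of a variable of $w$. By Lemma~\ref{lem:cut}, we may compute $\pE[w]$ with this cut. For Boolean $x$, the substitution $\sigma_{\kappa,\pi}$ gives Boolean values to all variables of $\Sq_D$. Hence $\pE$ is unchanged by multilinearization, and it takes the same value on the two sides of \eqref{eq:sos}.

The substitution also satisfies every clause that comes from a small equation and has no variable in a selected step. So $\pE[p_CA_C]=0$ for all clauses from small equations, by applying the previous paragraph to each monomial of $p_CA_C$. For the unit clauses on block $D$, Lemma~\ref{lem:base}(b) gives $|\pE[p_CA_C]|\le\eps(n+1)^{2D}\|p_C\|_1$. Using Lemma~\ref{lem:almost} for the squares, we obtain
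\[
1\le\eps\,(V+1)^D(n+1)^{2D}\,W .
\]
Thus $W\ge2^{2^D-O(D\log D)}\ge2^{2^{D-1}}$ for large $D$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bits}]
Take $\Sq_D^\oplus$, which has $N=O(D^7)$ variables. Substituting the parities into the refutation of Lemma~\ref{lem:upper} gives a refutation of degree $6$ and polynomial size. By Lemma~\ref{lem:xor} and Theorem~\ref{thm:bits}, every refutation has size at least $(4/3)^D$ or weight at least $2^{2^{D-1}}$. In both cases it takes $2^{\Omega(D)}$ bits.
\end{proof}

\section{Conclusions}

On CNFs of constant width, the three usual ways of charging for the coefficients of an SOS proof are now separated, with exponential gaps:
\[
\text{unary SOS}\;<\;\text{binary SOS}\;<\;\text{SOS with free coefficients},\qquad
\text{Resolution}\not\le\text{unary SOS}.
\]
The first gap already occurs for formulas with short, narrow resolution refutations. The second shows that no algorithm can always print a constant-degree SOS refutation of a CNF in binary in polynomial time, even when one is promised to exist.

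We have not optimized the exponents $1/15$ and $1/7$. It would be interesting to know whether some Horn formula requires weight $2^{N^{1-o(1)}}$ all the way up to degree $N^{1-o(1)}$. Our results concern the cost of writing a refutation down. They do not determine whether the existence of a constant-degree refutation can be decided in polynomial time.

\begin{thebibliography}{99}\small
\bibitem{ALN16} A.~Atserias, M.~Lauria and J.~Nordstr\"om. Narrow proofs may be maximally long. \emph{ACM Trans.\ Comput.\ Logic}, 2016.
\bibitem{Bei94} R.~Beigel. Perceptrons, PP, and the polynomial hierarchy. \emph{Comput.\ Complexity}, 1994.
\bibitem{BS09} E.~Ben-Sasson. Size-space tradeoffs for resolution. \emph{SIAM J.\ Comput.}, 2009.
\bibitem{BVW07} H.~Buhrman, N.~Vereshchagin and R.~de Wolf. On computation and communication with small bias. CCC 2007.
\bibitem{CM17} A.~Chattopadhyay and N.~S.~Mande. Weights at the bottom matter when the top is heavy. arXiv preprint, 2017.
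\bibitem{DMR09} S.~Dantchev, B.~Martin and M.~Rhodes. Tight rank lower bounds for the Sherali--Adams proof system. \emph{Theoret.\ Comput.\ Sci.}, 2009.
\bibitem{dRMN20} S.~F.~de Rezende, O.~Meir, J.~Nordstr\"om, T.~Pitassi, R.~Robere and M.~Vinyals. Lifting with simple gadgets and applications to circuit and proof complexity. FOCS 2020; arXiv:2001.02144.
\bibitem{GP04} K.~Gatermann and P.~A.~Parrilo. Symmetry groups, semidefinite programs, and sums of squares. \emph{J.\ Pure Appl.\ Algebra}, 2004.
\bibitem{GHJ22} M.~G\"o\"os, A.~Hollender, S.~Jain, G.~Maystre, W.~Pires, R.~Robere and R.~Tao. Separations in proof complexity and TFNP. FOCS 2022; \emph{J.\ ACM}, 2024.
\bibitem{Gri01} D.~Grigoriev. Complexity of Positivstellensatz proofs for the knapsack. \emph{Comput.\ Complexity}, 2001.
\bibitem{GZ12} V.~Guruswami and Y.~Zhou. Tight bounds on the approximability of almost-satisfiable Horn SAT and exact hitting set. \emph{Theory of Computing}, 2012.
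\bibitem{Hak21} T.~Hakoniemi. Monomial size vs.\ bit-complexity in Sums-of-Squares and Polynomial Calculus. LICS 2021.
\bibitem{MP69} M.~Minsky and S.~Papert. \emph{Perceptrons}. MIT Press, 1969.
\bibitem{OD17} R.~O'Donnell. SOS is not obviously automatizable, even approximately. ITCS 2017.
\bibitem{Pot19} A.~Potechin. Sum of squares lower bounds from symmetry and a good story. ITCS 2019.
\bibitem{RW17} P.~Raghavendra and B.~Weitz. On the bit complexity of sum-of-squares proofs. ICALP 2017.
\bibitem{RSST18} A.~Raymond, J.~Saunderson, M.~Singh and R.~R.~Thomas. Symmetric sums of squares over $k$-subset hypercubes. \emph{Math.\ Program.}, 2018.
\bibitem{Spa08} R.~\v{S}palek. A dual polynomial for OR. arXiv preprint, 2008.
\end{thebibliography}

\end{document}
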